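\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\T}{\mathbb T^2}
\newcommand{\m}{\mathfrak m}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks
\begin{document}

\title[Compressible Navier--Stokes--Maxwell equations]{Global weak solutions of the 2D compressible Navier--Stokes--Maxwell equations with large data and vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional barotropic compressible Navier--Stokes equations, coupled to the full Maxwell equations through Ohm's law and the Lorentz force. We show that a global weak solution exists for every adiabatic exponent $\gamma>1$ and all periodic initial data of finite energy. Vacuum is allowed, and the electromagnetic field is only square integrable. The corresponding result was known in one space dimension [C.~Yu, arXiv:2609.24960]. The main point is the strong compactness of the magnetic field. A logarithmic limiting Sobolev embedding against measures and a Gronwall inequality along light rays confine any loss of compactness to a family of rays of small capacity. The momentum equation, tested against a potential adapted to the density, then shows that the fluid does almost no work on these rays.
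\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The Navier--Stokes--Maxwell equations describe a viscous, electrically conducting gas together with the electromagnetic field that it carries; see, e.g., Imai \cite{IMAI} and Kawashima \cite{KAW}. For a barotropic, quasi-neutral gas, and with the speed of light equal to one, they are
\begin{equation}\label{nsm}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma-\dv\Sigma=j\times B,\\
\partial_tE-\curl B=-j,\qquad j=\sigma(E+u\times B),\\
\partial_tB+\curl E=0,\qquad \dv B=0,
\end{array}
\right.
\end{equation}
where $\Sigma=\mu\nabla u+(\mu+\lambda)(\dv u)\,\mathrm{Id}$. The unknowns are the density $\rho\geq0$, the velocity $u$, the electric field $E$ and the magnetic field $B$, while $j$ is the current. The constants satisfy $\gamma>1$, $\sigma>0$, $\mu>0$ and $\mu+\lambda\geq0$. In two dimensions, the fields $u,E,B$ take values in $\mathbb R^3$ and depend on $x=(x_1,x_2)$, and $\nabla=(\partial_1,\partial_2,0)$.

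In the absence of the field, global weak solutions with large data were constructed by Lions \cite{LIONS}, and in the range $\gamma>d/2$, where $d$ is the dimension, by Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} and Feireisl \cite{FEI}. If the displacement current $\partial_tE$ is dropped from (\ref{nsm}), one obtains the compressible magnetohydrodynamic equations, to which this theory was extended by Ducomet--Feireisl \cite{DF} and Hu--Wang \cite{HW}. In that model $j=\curl B$, so the Joule dissipation controls $\nabla B$ and the magnetic field is compact.

When the displacement current is kept, the field equations are hyperbolic. The energy bounds $j$ and $B$ only in $L^2$, and this does not allow one to pass to the limit in $j\times B$. For compressible fluids, smooth solutions near equilibrium were obtained by Kawashima \cite{KAW}, and the magnetohydrodynamic approximation was justified for smooth solutions by Kawashima--Shizuta \cite{KS} and Jiang--Li \cite{JL}. For incompressible fluids in the plane, Masmoudi \cite{MAS} used a logarithmic inequality to prove global well-posedness for large fields in $H^s$, $s>0$. We refer to Germain--Ibrahim--Masmoudi \cite{GIM}, Miao--Zheng \cite{MZ} and Ars\'enio--Gallagher \cite{AG} for rougher data and further developments, and to Ars\'enio--Houamed--Said-Houari \cite{AHS} for incompressible fluids of variable density. The incompressible theory has parabolic regularity estimates for the velocity at its disposal. For weak solutions of (\ref{nsm}) the density may vanish or be unbounded, and no such estimates are available.

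The closest results to ours are two recent papers of Yu. In \cite{YU1} he constructs global finite energy weak solutions of the barotropic system in one space dimension, for all $\gamma>1$ and with vacuum. His proof rests on a property of the Maxwell--Ohm equations alone: if the velocities converge weakly in $L^2(0,T;H^1)$ and the initial fields converge strongly, then the fields converge strongly. In \cite{YU2} he studies the same question for a prescribed velocity in two and three dimensions, and exhibits defects of the Lorentz force at the critical Sobolev exponent. In two dimensions the space $H^1$ supplied by the energy is critical.

Our purpose is to solve the existence problem in two dimensions. We work on $\T=(\mathbb R/2\pi\mathbb Z)^2$, with the initial condition
\begin{equation}\label{ic}
(\rho,\rho u,E,B)|_{t=0}=(\rho_0,m_0,E_0,B_0).
\end{equation}
We say that the data have finite energy if
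\begin{equation}\label{data}
\begin{gathered}
0\leq\rho_0\in L^\gamma,\quad \rho_0\not\equiv0,\quad m_0=0\mbox{ on }\{\rho_0=0\},\quad m_0/\sqrt{\rho_0}\in L^2,\\
E_0,B_0\in L^2,\quad\dv B_0=0,
\end{gathered}
\end{equation}
where $m_0/\sqrt{\rho_0}$ is set equal to zero on $\{\rho_0=0\}$.

Function spaces and integrals are over $\T$ unless another domain is shown. We write $\|\cdot\|_r$ for the norm of $L^r$, and $L^p_TX$ for $L^p(0,T;X)$. The space of weakly continuous functions from $[0,T]$ to $X$ is $C_w([0,T];X)$.

\begin{definition}\label{def}
A global finite energy weak solution of (\ref{nsm})--(\ref{ic}) is a quadruple $(\rho,u,E,B)$, with $\rho\geq0$, which has the following properties.

(i) For every $T>0$,
\begin{equation}\label{class}
\begin{gathered}
\rho\in C_w([0,T];L^\gamma),\quad\rho u\in C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}),\quad u\in L^2_TH^1,\\
(E,B)\in C([0,T];L^2),\quad j\in L^2_TL^2.
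\end{gathered}
\end{equation}

(ii) System (\ref{nsm}) holds in distributions, (\ref{ic}) holds, and the density is renormalized, that is,
$$
\partial_tb(\rho)+\dv(b(\rho)u)+(b'(\rho)\rho-b(\rho))\dv u=0
$$
for every $b\in C^1([0,\infty))$ that is constant near infinity.

(iii) For almost every $t>0$,
\begin{equation}\label{energy}
\mathcal E(t)+\int_0^t\!\!\int\Big(\mu|\nabla u|^2+(\mu+\lambda)(\dv u)^2+\frac{|j|^2}{\sigma}\Big)dxds\leq\mathcal E_0,
\end{equation}
where $\mathcal E=\int\big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}+\frac12|E|^2+\frac12|B|^2\big)dx$, and $\mathcal E_0$ is the energy of the data.
\end{definition}

The main result is the following.

\begin{theorem}\label{main}
Let $\gamma>1$.

(i) For all initial data satisfying (\ref{data}), problem (\ref{nsm})--(\ref{ic}) has a global finite energy weak solution.

(ii) Let $(\rho^\nu,u^\nu,E^\nu,B^\nu)$ be any sequence of global finite energy weak solutions whose data converge to data satisfying (\ref{data}), in the sense that $\rho_0^\nu\to\rho_0$ in $L^\gamma$ and
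$$
(m_0^\nu/\sqrt{\rho_0^\nu},E_0^\nu,B_0^\nu)\to(m_0/\sqrt{\rho_0},E_0,B_0)\quad\mbox{in }L^2.
$$
Then a subsequence converges in distributions to a global finite energy weak solution $(\rho,u,E,B)$ with the limiting data, and $B^\nu\to B$ in $C([0,T];L^2)$ for every $T>0$.
\end{theorem}

\begin{remark}
(i) To our knowledge, this is the first global existence theorem for (\ref{nsm}) with arbitrary finite energy data in more than one dimension. The range of $\gamma$ is that of the two-dimensional Lions--Feireisl theory without a field.

(ii) Uniqueness is not asserted. The proof uses that $H^1$ misses $L^\infty$ only by a logarithm, and it does not apply in three dimensions.
\end{remark}

A similar difficulty arises in the work of Li--Titi \cite{LT} on the Boussinesq equations with vertical dissipation. There too the coefficient in an energy inequality is an $L^\infty$ norm that is just out of reach. Li and Titi turn the slow growth in $r$ of the $L^r$ norms into a limiting Sobolev embedding of the type of \cite{BG,BW}, and they close the estimate by a Gronwall lemma that tolerates the logarithm of a much stronger norm. In our problem, the field at frequency $N$ is amplified at the rate $|u|$, and a logarithmic embedding bounds the total amplification by $\exp(C\sqrt{\log N})$. Errors of size $N^{-c}$ are therefore harmless. This is not yet compactness in $L^2$, and we need a localized embedding and a Gronwall inequality along rays.

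We first bound the velocity by a function $W$ whose part at frequency $N$ varies only on the much longer scale $N^{-1/32}$. Because the embedding is logarithmic, this change of scale costs only a constant (Lemma \ref{lemlog}). Geometric optics then becomes accurate. We call a light ray \emph{bad} if the integral of $W$ along it is at least $M$. The $L^r$ norms of $W$ on segments grow like $\sqrt r$, and a Gronwall inequality along rays (Lemma \ref{lemgro}) shows that away from the bad rays the high frequencies grow at most by the factor $e^{CM}$. The same embedding shows that the bad rays have logarithmic capacity $O(M^{-2})$.

It remains to see that little energy is fed into the bad rays, and here the fluid equations are needed. A wave travelling in the direction $\omega$ satisfies $E\approx B\times\omega$, so that
$$
j\cdot E\approx\omega\cdot(j\times B).
$$
Hence the energy that the wave receives equals the momentum that it receives. A viscous stress in $L^2$ can transmit only a small force to a set of small capacity. The pressure and the convective flux are not known to be in $L^2$, and they require two further arguments. The pressure is controlled by a Morawetz estimate in the frame of the ray. For the convective flux, we switch off each dyadic piece of the capacitary potential at the times when too much mass lies near the ray. The Morawetz estimate shows that such times are rare when $\gamma>1$, and the continuity equation controls the cost of switching.

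Several of the tools are classical. The majorant $W$ is related to the tangential maximal functions of Nagel--Rudin--Shapiro \cite{NRS}. Lemma \ref{lemgro} combines Trudinger's exponential integrability \cite{TRU} with the transversality of waves travelling in opposite directions, as used by Tartar \cite{TAR} in one dimension. Equilibrium measures are taken from potential theory \cite{LAN}, and capacitary test functions are familiar from Cioranescu--Murat \cite{CM}. Proposition \ref{propflux} is a form of Alinhac's ghost weight estimate \cite{ALI}. The multiplier in Proposition \ref{propmor} is that of Morawetz \cite{MOR}; see Plotnikov--Weigant \cite{PW} for related weighted estimates of the pressure.

Section \ref{sec2} contains the embedding, the Gronwall inequality and two auxiliary lemmas. Sections \ref{sec3} and \ref{sec4} treat the good and the bad rays, respectively, and lead to the compactness of the magnetic field, Theorem \ref{thmcomp}. In section \ref{sec5} we combine it with the Lions--Feireisl theory, which we quote, to prove Theorem \ref{main}.

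\section{Preliminaries}\label{sec2}

Fix a smooth nonincreasing function $\phi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For integers $k\geq0$ let
$$
S_k=\phi(2^{-k}|D|),\qquad\Delta_0=S_0,\qquad\Delta_{k+1}=S_{k+1}-S_k,
$$
and let $S_\infty$ be the identity. For $x\in\T$, the symbol $|x|$ denotes the distance from $x$ to $0$. We use the truncated logarithmic kernel
$$
G_n(x)=\sum_{k=0}^n\phi_k(x),\qquad\phi_k(x)=\phi(2^k|x|),
$$
which satisfies
\begin{equation}\label{Glog}
\log_2\frac{1}{|x|+2^{-n}}\leq G_n(x)\leq\min\Big\{n+1,\ \log_2^+\frac4{|x|}\Big\}.
\end{equation}
A \emph{ray} is a pair $z=(x_0,\omega)\in\mathcal L=\T\times\mathbb S^1$, and its position at time $t$ is $z(t)=x_0+t\omega$. Vectors of $\mathbb R^2$ are regarded as vectors of $\mathbb R^3$ with vanishing third component.

We begin with a non-endpoint Strichartz estimate.

\begin{lemma}\label{lemstr}
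For $T>0$ and $k\geq0$, one has
$$
\|e^{-it|D|}\Delta_kf\|_{L^2_TL^\infty}\leq C_T2^{3k/4}\|f\|_2.
$$
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. For $k\geq1$, the kernel of $e^{-it|D|}\Delta_k^2$ on $\mathbb R^2$ is bounded by $C2^{3k/2}|t|^{-1/2}$, see \cite[Chapter 8]{BCD}, and by $C4^k(2^k|x|)^{-3}$ for $|x|\geq2|t|$. Its periodization is therefore bounded by $C_T2^{3k/2}|t|^{-1/2}$ for $|t|\leq T$. The $TT^*$ argument and Young's inequality in time give the result.
\end{proof}

For $v\in H^1$ we define
\begin{equation}\label{Wdef}
W_n[v]=\sum_{k=0}^nw_k,\qquad w_k(x)=\max_{y\in\T}|\Delta_kv(y)|\big(1-2^{k/32}|x-y|\big)_+.
\end{equation}
The map $v\mapsto W_n[v]$ is continuous from $H^1$ to $C(\T)$, and $W_n[v]$ is nondecreasing in $n$. When $\m$ is a Dirac mass, inequality (\ref{logemb}) below gives $\|S_nv\|_\infty\leq C\sqrt{n+1}\|v\|_{H^1}$, which is the core of the Brezis--Gallou\"et inequality.

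\begin{lemma}[Logarithmic embedding against measures]\label{lemlog}
Let $v\in H^1$ and $W_n=W_n[v]$. With an absolute constant $C$, one has
\begin{equation}\label{Wlip}
|S_nv|\leq W_n,\qquad\|\nabla W_n\|_\infty\leq C2^{n/32}\|v\|_{H^1},
\end{equation}
and, for every finite positive measure $\m$ on $\T$,
\begin{equation}\label{logemb}
\int W_n\,d\m\leq C\|v\|_{H^1}\Big(\iint G_n(x-y)\,d\m(x)d\m(y)\Big)^{1/2}.
\end{equation}
Moreover, for all $x\in\T$, $\omega\in\mathbb S^1$ and $2\leq r<\infty$,
\begin{equation}\label{Wr}
\Big(\int_0^1W_n(x+s\omega)^r\,ds\Big)^{1/r}\leq C\sqrt r\,\|v\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\Delta_kv|\leq w_k$. By Bernstein's inequality, the Lipschitz constant of $w_k$ is at most $2^{k/32}\|\Delta_kv\|_\infty\leq C2^{k/32}\|v\|_{H^1}$. This proves (\ref{Wlip}).

Let $\mathcal Q_l$ be the partition of $\T$ into dyadic squares of side $2\pi2^{-l-4}$; their diameter is less than $2^{-l}$. Fix $k$, and put $l=\lfloor k/32\rfloor$. The values of $w_k$ on a square of $\mathcal Q_l$ involve only the values of $\Delta_kv$ on a bounded number of nearby squares. Since $\mathcal Q_k$ refines $\mathcal Q_l$,
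$$
\sum_{Q\in\mathcal Q_l}\sup_Qw_k^2\leq C\sum_{Q\in\mathcal Q_l}\sup_Q|\Delta_kv|^2\leq C\sum_{Q\in\mathcal Q_k}\sup_Q|\Delta_kv|^2\leq C4^k\|\Delta_kv\|_2^2.
$$
The last step uses the rescaled embedding $H^2(Q)\subset L^\infty(Q)$ and Bernstein's inequality. Also, $\sum_{Q\in\mathcal Q_l}\m(Q)^2\leq\iint\phi_l(x-y)\,d\m d\m$. By the Cauchy--Schwarz inequality,
$$
\int w_k\,d\m\leq C2^k\|\Delta_kv\|_2\Big(\iint\phi_{\lfloor k/32\rfloor}(x-y)\,d\m(x)d\m(y)\Big)^{1/2}.
$$
We sum over $k\leq n$ and use the Cauchy--Schwarz inequality again. Each value of $\lfloor k/32\rfloor$ occurs at most $32$ times, and (\ref{logemb}) follows.

Finally, let $\m$ be the image of $g(s)ds$ under $s\mapsto x+s\omega$, where $g\geq0$ has norm one in $L^{r/(r-1)}(0,1)$. By (\ref{Glog}) and Young's inequality, the double integral in (\ref{logemb}) is at most $\|\log_2(4/|s|)\|_{L^{r/2}(-1,1)}\leq Cr$. Duality gives (\ref{Wr}).
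\end{proof}

The next lemma concerns the energy densities of two waves that travel in opposite directions. Each is amplified by an unbounded coefficient, and each is scattered into the other. We need the scattering term because, near vacuum, we have no control of the oscillations of the velocity in time.

\begin{lemma}[Gronwall inequality along rays]\label{lemgro}
Let $\omega\in\mathbb S^1$ and $\|a\|_{L^2(0,T)}\leq L$. Let $0\leq A\in L^1(0,T;C(\T))$ satisfy, for almost every $t$,
\begin{equation}\label{Ar}
\Big(\int_0^1A(t,x+s\omega)^r\,ds\Big)^{1/r}\leq\sqrt r\,a(t)\qquad\mbox{for all }x\in\T,\ r\geq2.
\end{equation}
Suppose that $0\leq f_\pm\in W^{1,1}(0,T;C^1(\T))$ and $0\leq R_\pm\in L^1_TL^1$ satisfy
$$
(\partial_t\pm\omega\cdot\nabla)f_\pm\leq A\big(f_\pm+\sqrt{f_+f_-}\big)+R_\pm.
$$
Set $\Phi_\pm(t,x)=\int_0^tA(s,x\mp(t-s)\omega)\,ds$. Then
$$
\sup_{0\leq t\leq T}\sum_\pm\int e^{-\Phi_\pm}f_\pm\,dx\leq C\sum_\pm\big(\|f_\pm(0)\|_1+\|R_\pm\|_{L^1_TL^1}\big),
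$$
where $C$ depends only on $T$ and $L$.
\end{lemma}

\begin{proof}
The functions $g_\pm=e^{-\Phi_\pm}f_\pm$ are continuous, they are absolutely continuous along the rays of direction $\pm\omega$, and
\begin{equation}\label{gpm}
(\partial_t\pm\omega\cdot\nabla)g_\pm\leq\tilde A\sqrt{g_+g_-}+R_\pm,\qquad\tilde A=Ae^{(\Phi_++\Phi_-)/2}.
\end{equation}
By (\ref{Ar}) and Minkowski's inequality, the $L^r$ norm of $\Phi_\pm(t)$ on a unit segment parallel to $\omega$ is at most $\sqrt{rT}L$. Summing the exponential series, we see that the integral of $e^{2(\Phi_++\Phi_-)}$ over such a segment is at most $C$. H\"older's inequality and (\ref{Ar}) with $r=4$ give
\begin{equation}\label{Atilde}
\int_0^1\tilde A(t,x+s\omega)^2\,ds\leq Ca(t)^2.
\end{equation}

Let $J=[t_0,t_1]\subset[0,T]$ have length at most one, and put
$$
g_\pm^*(x)=\max_{t\in J}g_\pm(t,x\pm t\omega).
$$
Integrating (\ref{gpm}) along rays and then over $\T$, we obtain
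\begin{equation}\label{gstar}
\|g_\pm^*\|_1\leq\|g_\pm(t_0)\|_1+\|R_\pm\|_{L^1(J\times\T)}+Y,
\end{equation}
where
$$
Y=\int_J\int\tilde A(t,x)\big(g_+^*(x-t\omega)g_-^*(x+t\omega)\big)^{1/2}dxdt.
$$
In $Y$ we replace $x$ by $x+s\omega$, average over $s\in[0,1]$, and apply the Cauchy--Schwarz inequality in $(s,t)$. By (\ref{Atilde}),
$$
Y\leq C\|a\|_{L^2(J)}\int\Big(\int_J\int_0^1g_+^*(x+(s-t)\omega)\,g_-^*(x+(s+t)\omega)\,dsdt\Big)^{1/2}dx.
$$
We take $s-t$ and $s+t$ as new variables. Each ranges over an interval of length at most $2$, so the Cauchy--Schwarz inequality in $x$ yields
$$
Y\leq C\|a\|_{L^2(J)}\|g_+^*\|_1^{1/2}\|g_-^*\|_1^{1/2}.
$$
If $C\|a\|_{L^2(J)}\leq\frac12$, then (\ref{gstar}) implies
$$
\sum_\pm\|g_\pm^*\|_1\leq2\sum_\pm\big(\|g_\pm(t_0)\|_1+\|R_\pm\|_{L^1(J\times\T)}\big).
$$
The interval $[0,T]$ can be divided into such intervals $J$, whose number depends only on $T$ and $L$. Iteration completes the proof.
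\end{proof}

The last lemma of this section says, in logarithmic terms, that two rays which are close on average are close at every time.

\begin{lemma}\label{lemray}
There is a constant $C_1$, depending only on $T$, such that for all $n\geq0$, $z,z'\in\mathcal L$, $x\in\T$ and $t_0\in[0,T]$,
\begin{gather}
\int_0^TG_n(x-z(t))\,dt\leq C_1,\label{ray1}\\
\int_0^T\big(1+G_n(z(t)-z'(t))\big)dt\leq C_1\big(1+G_n(z(t_0)-z'(t_0))\big).\label{ray2}
\end{gather}
\end{lemma}

\begin{proof}
Let $y(t)=y_0+tb$, with $0<|b|\leq2$. For $t\in[0,T]$, a lift of this path to $\mathbb R^2$ meets at most $C$ of the discs of radius $2^{1-k}$ centered on $2\pi\mathbb Z^2$. Hence
\begin{equation}\label{ray3}
\int_0^T\phi_k(y(t))\,dt\leq C2^{-k}/|b|.
\end{equation}
Taking $|b|=1$ and summing over $k$ gives (\ref{ray1}).

For (\ref{ray2}), let $y(t)=z(t)-z'(t)$, let $b$ be its velocity, and put $d=|y(t_0)|$. There are at most $G_n(y(t_0))+2$ indices $k\leq n$ with $2^kd<4$, and each contributes at most $T$. If $2^kd\geq4$, then $\phi_k(y(t))$ vanishes on $[0,T]$ unless $T|b|\geq d/2$. In that case its integral is at most $C2^{-k}/d$ by (\ref{ray3}). The sum of these contributions is bounded.
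\end{proof}

\section{Compactness of the magnetic field: good rays}\label{sec3}

In order to treat exact and approximate solutions together, we consider, for $h\in\mathbb N\cup\{\infty\}$, the system
\begin{equation}\label{app}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P-\dv\Sigma=S_h(j\times B),\\
\partial_tE-\curl B=-j,\qquad j=\sigma(E+v\times B),\qquad v=S_hu,\\
\partial_tB+\curl E=0,\qquad\dv B=0.
\end{array}
\right.
\end{equation}
Fix $T,K>0$. A distributional solution $(\rho,u,P,E,B)$ of (\ref{app}) on $[0,T]$ will be called \emph{admissible} if it has the regularity (\ref{class}), if $\rho\geq0$ and $P\geq\rho^\gamma$, and if
\begin{equation}\label{bound}
\big\|\rho|u|^2+P+|E|^2+|B|^2\big\|_{L^\infty_TL^1}+\|u\|_{L^2_TH^1}^2+\|j\|_{L^2_TL^2}^2\leq K.
\end{equation}
In this section and the next, we consider admissible solutions, and $C$ depends only on $T,K,\gamma,\mu,\lambda,\sigma$. In particular, it does not depend on $h$, or on the parameters $n$ and $M$ introduced below. From (\ref{bound}) we have
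\begin{equation}\label{bound2}
\sup_{0\leq t\leq T}\big(\|\rho(t)\|_\gamma+\|\rho u(t)\|_{\frac{2\gamma}{\gamma+1}}\big)+\|v\times B\|_{L^2_TL^2}+\|j\times B\|_{L^2_TL^1}\leq C.
\end{equation}

Let $\cR=|D|^{-1}\curl$, with $\cR=0$ on constants. This operator is self-adjoint and maps real fields to real fields. Its square is the orthogonal projection onto the divergence free fields of mean zero. Set
$$
E_\perp=\cR^2E,\qquad Z=B-i\cR E.
$$
Since $\dv B=0$, the Maxwell equations give
\begin{equation}\label{Zeq}
\partial_tZ+i|D|Z=i\cR j.
\end{equation}
By Duhamel's formula and Lemma \ref{lemstr}, applied to $Z$, and because $B=\operatorname{Re}Z$,
\begin{equation}\label{Bstr}
\|S_kB\|_{L^2_TL^\infty}\leq C2^{3k/4}.
\end{equation}
We write $W_k(t,x)=W_k[v(t)](x)$.

We now decompose $Z$ according to frequency and direction. For $k\geq1$ put
$$
N=2^k,\qquad\theta=N^{-1/16},\qquad\ell=N^{-1/32}.
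$$
Choose a set $\Omega_k=-\Omega_k$ of at most $C/\theta$ equally spaced unit vectors, and smooth real functions $a_\omega(\xi)$, $\omega\in\Omega_k$, homogeneous of degree zero, such that
$$
\sum_{\omega\in\Omega_k}a_\omega^2=1,\qquad a_{-\omega}(\xi)=a_\omega(-\xi).
$$
We require that $a_\omega$ be supported within the angle $\theta/2$ of $\omega$, and that its angular derivatives of order $l$ be $O(\theta^{-l})$. Let
$$
q_{k,\omega}(D)=a_\omega(D)\Delta_k,\qquad Z_{k,\omega}=q_{k,\omega}(D)Z.
$$
Then $\sum_\omega\|q_{k,\omega}(D)f\|_2^2=\|\Delta_kf\|_2^2$.

We call a symbol $p$ \emph{adapted} to $(k,\omega)$ if it is supported where $N/4\leq|\xi|\leq4N$ and the angle between $\xi$ and $\omega$ is at most $\theta$, and if
$$
|(\omega\cdot\nabla_\xi)^{l}(\omega^\perp\cdot\nabla_\xi)^{l'}p|\leq C_{l,l'}N^{-l}(N\theta)^{-l'}\qquad\mbox{for all }l,l'\geq0.
$$
For example, $q_{k,\omega}$ is adapted. By rescaling, the inverse Fourier transform $\check p$ on $\mathbb R^2$ of an adapted symbol satisfies $\int_{\mathbb R^2}|y||\check p(y)|dy\leq C/(N\theta)$. Since $p(D)$ acts on periodic functions by convolution with $\check p$, we have
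\begin{equation}\label{comm}
\|[p(D),w]f\|_2\leq\frac{C}{N\theta}\|\nabla w\|_\infty\|f\|_2
\end{equation}
for every Lipschitz function $w$.

Finally, let $\eta_\ell\geq0$ be a standard even mollifier supported in $\{|x|\leq\ell\}$, and define the averaged energy densities
$$
f_{k,\omega}=\eta_\ell*|Z_{k,\omega}|^2.
$$
They satisfy the transport inequalities of Lemma \ref{lemgro}.

\begin{proposition}\label{propkin}
Let $k\geq1$ and $A_k=\sigma(1+W_k+C\|v\|_{H^1})$, with $C$ a large absolute constant. Then, for $\omega\in\Omega_k$,
$$
(\partial_t+\omega\cdot\nabla)f_{k,\omega}\leq A_k\Big(f_{k,\omega}+\sqrt{f_{k,\omega}f_{k,-\omega}}\Big)+R_{k,\omega},
$$
where $R_{k,\omega}\geq0$ and $\sum_\omega\|R_{k,\omega}\|_{L^1_TL^1}\leq CN^{-1/32}$.
\end{proposition}

\begin{proof}
We write $q_\omega=q_{k,\omega}(D)$ and $Z_\omega=Z_{k,\omega}$. Let $k'=\lfloor7k/8\rfloor$ and $v'=S_{k'}v$. By (\ref{Zeq}) and Ohm's law,
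$$
\partial_tZ_\omega+i|D|Z_\omega=\sigma(H_\omega+F^1_\omega+F^2_\omega+F^3_\omega),
$$
where
\begin{align*}
H_\omega&=iq_\omega\cR E-\omega\times(v'\times q_\omega B),\\
F^1_\omega&=i\cR q_\omega(v\times B)+\omega\times q_\omega(v\times B),\\
F^2_\omega&=-\omega\times q_\omega((v-v')\times B),\\
F^3_\omega&=-\omega\times\big(q_\omega(v'\times B)-v'\times q_\omega B\big).
\end{align*}
Let $[F]=\int_0^T(\sum_\omega\|F_\omega\|_2^2)^{1/2}dt$. The symbol of $i\cR$ is $-\frac{\xi}{|\xi|}\times$, so (\ref{bound2}) gives $[F^1]\leq C\theta$. Only frequencies of $B$ below $2^{\max\{k,l\}+2}$ contribute to $\Delta_k(\Delta_lv\times B)$. Thus, by (\ref{Bstr}),
\begin{align*}
[F^2]&\leq\sum_{l>k'}\|\Delta_lv\|_{L^2_TL^2}\|S_{\max\{k,l\}+2}B\|_{L^2_TL^\infty}\\
&\leq C\sum_{l>k'}2^{-l}2^{\frac34\max\{k,l\}}\leq CN^{-1/8}.
\end{align*}
We have $\|\nabla v'\|_\infty\leq CN^{7/8}\|v\|_{H^1}$, and there are at most $C/\theta$ directions. Hence (\ref{comm}) gives
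$$
[F^3]\leq C\theta^{-1/2}(N\theta)^{-1}N^{7/8}=CN^{-1/32}.
$$
With $F_\omega=F^1_\omega+F^2_\omega+F^3_\omega$, we conclude that
\begin{equation}\label{err1}
\sum_\omega\big\||Z_\omega||F_\omega|\big\|_{L^1_TL^1}\leq CN^{-1/32}.
\end{equation}

Next, $q_\omega\overline Z=\overline{Z_{-\omega}}$. Since $B$ and $-\cR E$ are the real and imaginary parts of $Z$, both $|q_\omega B|$ and $|q_\omega\cR E|$ are at most $\frac12(|Z_\omega|+|Z_{-\omega}|)$. As $|v'|\leq W_k$, it follows that
$$
2|Z_\omega||H_\omega|\leq(1+W_k)\big(|Z_\omega|^2+|Z_\omega||Z_{-\omega}|\big).
$$
By (\ref{Wlip}), the function $W_k$ varies by at most $C\|v\|_{H^1}$ on discs of radius $\ell$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{mainterm}
\eta_\ell*(2\sigma|Z_\omega||H_\omega|)\leq A_k\Big(f_{k,\omega}+\sqrt{f_{k,\omega}f_{k,-\omega}}\Big).
\end{equation}

On the support of $q_{k,\omega}$ we have
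$$
|\xi|-\omega\cdot\xi=\frac{(\omega^\perp\cdot\xi)^2}{|\xi|+\omega\cdot\xi}=N\theta^2p_\omega(\xi)
$$
for a real adapted symbol $p_\omega$. Therefore
\begin{equation}\label{dens}
(\partial_t+\omega\cdot\nabla)|Z_\omega|^2=2\sigma\operatorname{Re}\big(\overline{Z_\omega}\cdot(H_\omega+F_\omega)\big)+D_\omega,
\end{equation}
where $D_\omega=2N\theta^2\operatorname{Im}(\overline{Z_\omega}\cdot p_\omega(D)Z_\omega)$. The operator $p_\omega(D)$ is self-adjoint. For real Lipschitz $w$ we thus obtain from (\ref{comm}) that
$$
\Big|\int wD_\omega\,dx\Big|=N\theta^2\big|\langle[p_\omega(D),w]Z_\omega,Z_\omega\rangle\big|\leq C\theta\|\nabla w\|_\infty\|Z_\omega\|_2^2.
$$
Taking $w=\eta_\ell*\tilde w$ with $\|\tilde w\|_\infty\leq1$, we find
\begin{equation}\label{err2}
\|\eta_\ell*D_\omega\|_1\leq C\theta\ell^{-1}\|Z_\omega\|_2^2=CN^{-1/32}\|Z_\omega\|_2^2.
\end{equation}
The proposition follows by convolving (\ref{dens}) with $\eta_\ell$ and using (\ref{err1}), (\ref{mainterm}) and (\ref{err2}).
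\end{proof}

For an integer $n\geq1$ and a number $M\geq1$, define the set of bad rays and the good set at time $t$ by
\begin{equation}\label{badset}
\mathcal B=\Big\{z\in\mathcal L:\int_0^TW_n(s,z(s))\,ds\geq M\Big\},\qquad\mathcal G_t=\T\setminus\{z(t):z\in\mathcal B\}.
\end{equation}
The set $\mathcal B$ is compact. On the good set, the high frequencies are controlled by those of the data.

\begin{proposition}\label{propgood}
For $0\leq k_0<n$ and $t\in[0,T]$, one has
$$
\int_{\mathcal G_t}|(S_n-S_{k_0})E_\perp(t)|^2dx\leq Ce^{CM}\Big(\sum_{k>k_0}\|\Delta_kZ(0)\|_2^2+2^{-k_0/32}\Big).
$$
\end{proposition}

\begin{proof}
Fix $t$, assume that $\mathcal G_t$ is not empty, and let $k_0<k\leq n$. By (\ref{Wr}), the function $A_k$ satisfies (\ref{Ar}) with $a=C(1+\|v\|_{H^1})$, for every direction. We apply Lemma \ref{lemgro} to each pair $f_{k,\pm\omega}$ and sum over $\omega$. By Proposition \ref{propkin}, this gives
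\begin{equation}\label{weighted}
\sum_{\omega\in\Omega_k}\int e^{-\Phi_{k,\omega}}f_{k,\omega}(t)\,dx\leq C\big(\|\Delta_kZ(0)\|_2^2+N^{-1/32}\big),
\end{equation}
where $\Phi_{k,\omega}(x)=\int_0^tA_k(s,x-(t-s)\omega)ds$.

No bad ray passes through $\mathcal G_t$ at time $t$, and $W_k\leq W_n$. Hence $\Phi_{k,\omega}\leq CM$ on $\mathcal G_t$. By (\ref{Wlip}) we have $\|\nabla\Phi_{k,\omega}\|_\infty\leq C/\ell$, so the same bound, with a larger $C$, holds within distance $2\ell$ of $\mathcal G_t$. Let
$$
\beta_k(x)=\big(1-\ell^{-1}\dist(x,\mathcal G_t)\big)_+.
$$
Then (\ref{weighted}) implies
\begin{equation}\label{local}
\begin{aligned}
\sum_\omega\|\beta_kZ_{k,\omega}(t)\|_2^2&\leq\sum_\omega\int_{\dist(x,\mathcal G_t)\leq2\ell}f_{k,\omega}(t)\,dx\\
&\leq Ce^{CM}\big(\|\Delta_kZ(0)\|_2^2+N^{-1/32}\big).
\end{aligned}
\end{equation}

To reassemble the pieces, consider the adapted matrix symbols
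$$
\tilde q_{k,\omega}(\xi)=\big(\phi(2^{-k-1}|\xi|)-\phi(2^{-k+2}|\xi|)\big)\,a_\omega(\xi)\,\frac{i\xi}{|\xi|}\times.
$$
They satisfy $\Delta_k\cR Z=\sum_\omega\tilde q_{k,\omega}(D)Z_{k,\omega}$ and $\sum_{k,\omega}|\tilde q_{k,\omega}|^2\leq C$. On $\mathcal G_t$ we have $\beta_k=1$, and therefore
$$
(S_n-S_{k_0})\cR Z=\sum_{k,\omega}\tilde q_{k,\omega}(D)(\beta_kZ_{k,\omega})-\sum_{k,\omega}[\tilde q_{k,\omega}(D),\beta_k]Z_{k,\omega}\quad\mbox{on }\mathcal G_t,
$$
the sums being over $k_0<k\leq n$ and $\omega\in\Omega_k$. By Plancherel's theorem, the squared $L^2$ norm of the first sum is at most $C\sum_{k,\omega}\|\beta_kZ_{k,\omega}\|_2^2$, which is controlled by (\ref{local}). By (\ref{comm}), the terms of the second sum with a given $k$ have total $L^2$ norm at most $C\theta^{-1/2}(N\theta\ell)^{-1}=CN^{-7/8}$. Since $E_\perp=-\operatorname{Im}\cR Z$, the proof is complete.
\end{proof}

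\section{Compactness of the magnetic field: bad rays}\label{sec4}

We now estimate the work done on the field along the bad rays. We shall test the first two equations of (\ref{app}) on $[0,t]\times\T$ against Lipschitz functions. This is justified by mollification, since all the fluxes are integrable and $\rho$ and $\rho u$ are weakly continuous in time.

The first estimate says that, near a ray, the field looks on average like a wave travelling along that ray.

\begin{proposition}\label{propflux}
For every ray $z=(x_0,\omega)$ and every $n$,
$$
\int_0^T\!\!\int G_n(x-z(t))\,|E-B\times\omega|^2\,dxdt\leq C.
$$
\end{proposition}

\begin{proof}
Let $\mathfrak e=\frac12(|E|^2+|B|^2)$. Mollifying the Maxwell equations in $x$ and passing to the limit, we obtain Poynting's identity
$$
\partial_t\mathfrak e+\dv(E\times B)=-j\cdot E.
$$
Let $0<\delta\leq1$, and represent $y=x-z(t)$ in $[-\pi,\pi)^2$. We test the identity against $\phi_0(y)\beta(\omega\cdot y)$, where $\beta(s)=\max\{-1,\min\{1,s/\delta\}\}$. All terms in which $\beta$ is not differentiated are bounded by (\ref{bound}). Hence
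$$
\frac1\delta\int_0^T\!\!\int_{|\omega\cdot y|<\delta}\phi_0(y)\big(\mathfrak e-\omega\cdot(E\times B)\big)dxdt\leq C.
$$
Because $2\mathfrak e-2\omega\cdot(E\times B)=|E-B\times\omega|^2+(\omega\cdot B)^2$, it follows that
$$
\int_0^T\!\!\int_{|x-z(t)|<\delta}|E-B\times\omega|^2\,dxdt\leq C\delta.
$$
We take $\delta=2^{1-k}$ and sum over $k\geq1$. The term $k=0$ of $G_n$ is controlled by (\ref{bound}).
\end{proof}

The second estimate controls the pressure near a family of rays.

\begin{proposition}\label{propmor}
Let $\m$ be a probability measure on $\mathcal L$, let $0<\delta\leq1$, and set
\begin{equation}\label{Idef}
\mathcal I(t,x)=\int_{\mathcal L}\frac{d\m(z)}{|x-z(t)|+\delta}.
\end{equation}
Then
$$
\int_0^T\!\!\int P\,\mathcal I\,dxdt\leq C\big(1+\|\mathcal I\|_{L^2_TL^2}\big).
$$
\end{proposition}

\begin{proof}
The smooth function $\Psi(y)=\phi_0(y)\sqrt{\delta^2+|y|^2}$ satisfies, uniformly in $\delta$,
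$$
|\nabla\Psi|\leq C,\quad\nabla^2\Psi\geq-C\,\mathrm{Id},\quad|\nabla^2\Psi|\leq\frac C{|y|+\delta},\quad\Delta\Psi\geq\frac1{|y|+\delta}-C.
$$
Fix a ray $z=(x_0,\omega)$, and evaluate $\Psi$ at $y=x-z(t)$. We test the momentum equation against $\nabla\Psi$ and the continuity equation against $\omega\cdot\nabla\Psi$, and subtract:
\begin{align*}
\Big[\int\rho(u-\omega)\cdot\nabla\Psi\,dx\Big]_0^T=\int_0^T\!\!\int\Big(&\rho(u-\omega)\otimes(u-\omega):\nabla^2\Psi+P\Delta\Psi\\
&-\Sigma:\nabla^2\Psi+S_h(j\times B)\cdot\nabla\Psi\Big)dxdt.
\end{align*}
The operators $S_h$ are uniformly bounded on $L^1$. By (\ref{bound}) and (\ref{bound2}), the left-hand side and the force term are bounded, and the convective term is bounded from below. Thus
$$
\int_0^T\!\!\int\frac{P}{|x-z(t)|+\delta}\,dxdt\leq C+C\int_0^T\!\!\int\frac{|\nabla u|}{|x-z(t)|+\delta}\,dxdt.
$$
It remains to integrate with respect to $\m$ and to apply the Cauchy--Schwarz inequality.
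\end{proof}

We next construct the cutoffs that remove the scale $2^{-k}$ when too much mass lies within that distance of a ray.

\begin{proposition}\label{propcut}
There are continuous functions $\zeta_k:[0,T]\times\mathcal L\to[0,1]$, $k\geq0$, each Lipschitz in $t$ uniformly in $z$, such that for every ray $z$,
\begin{equation}\label{cut1}
\sum_{k\geq0}\|1-\zeta_k(\cdot,z)\|_{L^2(0,T)}\leq C
\end{equation}
and
\begin{equation}\label{cut2}
\sum_{k\geq0}\int_0^T\!\!\int_{|x-z(t)|\leq2^{1-k}}\Big(2^k\zeta_k\,\rho(1+|u|)^2+|\partial_t\zeta_k|\,\rho|u|\Big)dxdt\leq C.
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha=\frac{\gamma-1}{2\gamma}$, and define
\begin{gather*}
\varrho_k(t,z)=\int\rho\,e^{-2^k|x-z(t)|}dx,\qquad\mathcal K_k(t,z)=\int\rho(1+|u|)^2e^{-2^k|x-z(t)|}dx,\\
\zeta_k(t,z)=\phi\big(2^{(1+\alpha)k}\varrho_k(t,z)\big).
\end{gather*}
By the continuity equation and the Cauchy--Schwarz inequality,
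\begin{equation}\label{massder}
|\partial_t\varrho_k|\leq2^k\int\rho(1+|u|)e^{-2^k|x-z(t)|}dx\leq2^k\sqrt{\varrho_k\mathcal K_k}.
\end{equation}
Together with (\ref{bound}), this gives the stated regularity of $\zeta_k$.

Apply Proposition \ref{propmor} with $\delta=2^{-k}$ and with $\m$ the Dirac mass at $z$. In this case $\|\mathcal I\|_{L^2_TL^2}\leq C\sqrt{k+1}$. Since $e^{-s}\leq(1+s)^{-1}$ and $P\geq\rho^\gamma$, H\"older's inequality yields
$$
\int_0^T\varrho_k^\gamma\,dt\leq C2^{-2(\gamma-1)k}\int_0^T\!\!\int\rho^\gamma e^{-2^k|x-z(t)|}dxdt\leq C\sqrt{k+1}\,2^{-(2\gamma-1)k}.
$$
If $\zeta_k\neq1$, then $\varrho_k>2^{-(1+\alpha)k}$. By Chebyshev's inequality, this happens on a set of times of measure at most $C\sqrt{k+1}\,2^{-(\gamma-1)k/2}$. As $\gamma>1$, we obtain (\ref{cut1}).

For (\ref{cut2}), only the times with $\varrho_k\leq2\cdot2^{-(1+\alpha)k}$ matter, because $\zeta_k$ and $\partial_t\zeta_k$ vanish at the others. The exponential weight is at least $e^{-2}$ on the disc $|x-z(t)|\leq2^{1-k}$. By (\ref{massder}), the integral over this disc in (\ref{cut2}) is therefore at most
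$$
C2^k\mathcal K_k+C2^{(1+\alpha)k}2^k\varrho_k\mathcal K_k\leq C2^k\mathcal K_k.
$$
Choose $p\in(1,\infty)$ with $(1+\alpha)(1-\frac1p)=1+\frac\alpha2$. By H\"older's inequality and the embedding of $H^1$ in $L^{2p\gamma/(\gamma-1)}$,
$$
\mathcal K_k\leq\varrho_k^{1-\frac1p}\Big(\int\rho(1+|u|)^{2p}dx\Big)^{\frac1p}\leq C2^{-(1+\frac\alpha2)k}\big(1+\|u\|_{H^1}^2\big)
$$
at these times. Thus the $k$-th term of (\ref{cut2}) is at most $C2^{-\alpha k/2}$.
\end{proof}

The three estimates combine into the following bound, which is the central step of the proof.

\begin{proposition}[Work along the bad rays]\label{propbad}
There is $M_0$, depending only on $T,K,\gamma,\mu,\lambda,\sigma$, with the following property. For every $M\geq M_0$ and $n\geq1$, there is a continuous function $\chi:[0,T]\times\T\to[0,1]$ such that $\chi(t,\cdot)=1$ outside $\mathcal G_t$, and
\begin{equation}\label{work}
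\sup_{x\in\T}\int_0^T\chi(t,x)\,dt\leq\frac C{M^2},\qquad\sup_{0\leq t\leq T}\Big|\int_0^t\!\!\int\chi\,j\cdot E_\perp\,dxds\Big|\leq\frac CM.
\end{equation}
\end{proposition}

\begin{proof}
If $\mathcal B$ is empty, take $\chi=0$. Since $\Delta_kv=0$ for $k\geq h+2$, replacing $n$ by $\min\{n,h+1\}$ does not change $\mathcal B$. We therefore assume that $\mathcal B\neq\emptyset$ and $n\leq h+1$.

\emph{Step 1. The equilibrium measure.} Consider the continuous symmetric kernel
$$
\kappa(z,z')=\int_0^T\big(1+G_n(z(t)-z'(t))\big)dt.
$$
Let $\m$ minimize $\iint\kappa\,d\m d\m$ among the probability measures on the compact set $\mathcal B$, and let $I$ be the minimum. Varying $\m$ in the direction of a Dirac mass, we find
\begin{equation}\label{frost}
\int\kappa(z,z')\,d\m(z')\geq I\qquad\mbox{for every }z\in\mathcal B.
\end{equation}
At each time we apply (\ref{logemb}) to the image of $\m$ under $z\mapsto z(t)$. By (\ref{badset}),
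$$
M\leq\int_0^T\!\!\int W_n(t,z(t))\,d\m(z)dt\leq C\|v\|_{L^2_TH^1}\sqrt I\leq C\sqrt I.
$$
With $C_1$ as in Lemma \ref{lemray}, set
\begin{equation}\label{eps}
\varepsilon=2C_1/I\leq CM^{-2}.
\end{equation}
We choose $M_0$ so large that $\varepsilon\leq1$. Writing $\omega$ for the direction of the ray $z$, we define
$$
U(t,x)=\varepsilon\int G_n(x-z(t))\,d\m(z),\qquad V(t,x)=\varepsilon\int G_n(x-z(t))\,\omega\,d\m(z).
$$
By (\ref{frost}) and (\ref{ray2}), for $z\in\mathcal B$ and $t\in[0,T]$,
$$
U(t,z(t))\geq\varepsilon(I/C_1-1)=2-\varepsilon\geq1.
$$
Hence $\chi=\min\{U,1\}$ equals one outside $\mathcal G_t$. By (\ref{ray1}) we have $\int_0^T\chi\,dt\leq C_1\varepsilon$, which gives the first bound in (\ref{work}).

Let $\mathcal I$ be given by (\ref{Idef}) with $\delta=2^{-n}$. The elementary inequality
$$
\int\frac{dx}{(|x-y|+\delta)(|x-y'|+\delta)}\leq C\Big(1+\log_2^+\frac1{|y-y'|+\delta}\Big)
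$$
and (\ref{Glog}) show that $\|\mathcal I\|_{L^2_TL^2}^2\leq CI\leq C/\varepsilon$. By Proposition \ref{propmor} and (\ref{bound}),
\begin{equation}\label{stress}
\varepsilon\int_0^T\!\!\int(P+|\Sigma|)\,\mathcal I\,dxdt\leq C\sqrt\varepsilon.
\end{equation}

\emph{Step 2. From work to momentum.} Let $\Theta(U,V)=V/\max\{U,1\}$ and $\psi_0=\Theta(U,V)$. Then
$$
\chi E-B\times\psi_0=\frac{\varepsilon}{\max\{U,1\}}\int G_n(x-z(t))(E-B\times\omega)\,d\m(z).
$$
By the Cauchy--Schwarz inequality,
$$
|\chi E-B\times\psi_0|^2\leq\varepsilon\int G_n(x-z(t))\,|E-B\times\omega|^2\,d\m(z),
$$
and Proposition \ref{propflux} gives $\|\chi E-B\times\psi_0\|_{L^2_TL^2}\leq C\sqrt\varepsilon$.

The longitudinal field satisfies $\partial_t(E-E_\perp)=-(1-\cR^2)j$. It follows that $|E-E_\perp|\leq E^*(x)$, where
$$
E^*=|(E-E_\perp)(0)|+\int_0^T|(1-\cR^2)j|\,dt,\qquad\|E^*\|_2\leq C.
$$
Since $\int_0^T\chi^2dt\leq C_1\varepsilon$ for every $x$, we get $\|\chi(E-E_\perp)\|_{L^2_TL^2}\leq C\sqrt\varepsilon$. Using the identity $j\cdot(B\times\psi_0)=\psi_0\cdot(j\times B)$, we conclude that
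\begin{equation}\label{workmom}
\Big|\int_0^t\!\!\int\chi\,j\cdot E_\perp\,dxds-\int_0^t\!\!\int\psi_0\cdot(j\times B)\,dxds\Big|\leq C\sqrt\varepsilon.
\end{equation}

\emph{Step 3. The test function.} We insert the cutoffs of Proposition \ref{propcut} into the potentials:
$$
(\tilde U,\tilde V)(t,x)=\varepsilon\int\sum_{k=0}^n\zeta_k(t,z)\,\phi_k(x-z(t))\,(1,\omega)\,d\m(z),\qquad\psi=\Theta(\tilde U,\tilde V).
$$
Both $(U,V)$ and $(\tilde U,\tilde V)$ take values in the convex cone $\{|V|\leq U\}$. On this cone,
$$
|\Theta(U,V)-\Theta(U',V')|\leq|U-U'|+|V-V'|.
$$
Hence $\psi$ is Lipschitz on $[0,T]\times\T$. Moreover, by Minkowski's inequality and (\ref{cut1}),
\begin{equation}\label{psiclose}
\|\psi-\psi_0\|_{L^2_TL^\infty}\leq2\varepsilon\int\sum_k\|1-\zeta_k(\cdot,z)\|_{L^2(0,T)}\,d\m(z)\leq C\varepsilon.
\end{equation}
Let $\mathbf 1_k$ be the indicator function of $\{|x-z(t)|\leq2^{1-k}\}$. Almost everywhere, we have
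\begin{align}
|\nabla\psi|&\leq C\varepsilon\int\sum_{k=0}^n2^k\zeta_k\mathbf 1_k\,d\m(z)\leq C\varepsilon\,\mathcal I,\label{psix}\\
|\partial_t\psi|&\leq C\varepsilon\int\sum_{k=0}^n\big(2^k\zeta_k+|\partial_t\zeta_k|\big)\mathbf 1_k\,d\m(z).\label{psit}
\end{align}
If $h<\infty$, then $\mathcal I\leq2^n\leq2^{h+1}$, so that $\|S_h\psi-\psi\|_\infty\leq C2^{-h}\|\nabla\psi\|_\infty\leq C\varepsilon$. Combining this with (\ref{psiclose}) and (\ref{bound2}), we obtain, for every $h$,
\begin{equation}\label{replace}
\Big|\int_0^t\!\!\int\psi_0\cdot(j\times B)\,dxds-\int_0^t\!\!\int\psi\cdot S_h(j\times B)\,dxds\Big|\leq C\varepsilon.
\end{equation}

\emph{Step 4. The momentum balance.} Testing the momentum equation against $\psi$ gives
\begin{align*}
\int_0^t\!\!\int\psi\cdot S_h(j\times B)\,dxds={}&\Big[\int\rho u\cdot\psi\,dx\Big]_0^t+\int_0^t\!\!\int\big(\Sigma:\nabla\psi-P\dv\psi\big)dxds\\
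&-\int_0^t\!\!\int\big(\rho u\cdot\partial_t\psi+\rho u\otimes u:\nabla\psi\big)dxds.
\end{align*}
Since $|\psi|\leq U$, at every time we have
$$
\Big|\int\rho u\cdot\psi\,dx\Big|\leq\varepsilon\|\rho u\|_{\frac{2\gamma}{\gamma+1}}\sum_{k\geq0}\|\phi_k\|_{\frac{2\gamma}{\gamma-1}}\leq C\varepsilon.
$$
The second term on the right is bounded by $C\sqrt\varepsilon$, by (\ref{psix}) and (\ref{stress}). The third is bounded by $C\varepsilon$, by the first inequality in (\ref{psix}), together with (\ref{psit}) and (\ref{cut2}). In view of (\ref{workmom}), (\ref{replace}) and (\ref{eps}), this proves the second bound in (\ref{work}).
\end{proof}

Propositions \ref{propgood} and \ref{propbad} yield the compactness that we need.

\begin{theorem}\label{thmcomp}
Let $(\rho^\nu,u^\nu,P^\nu,E^\nu,B^\nu)$ be admissible solutions of (\ref{app}), with the same $T$ and $K$, and with arbitrary $h_\nu\in\mathbb N\cup\{\infty\}$. Suppose that $(E^\nu,B^\nu)(0)$ converges in $L^2$. Then a subsequence of $(E^\nu_\perp,B^\nu)$ converges in $C([0,T];L^2)$.
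\end{theorem}

\begin{proof}
By (\ref{bound}), the Maxwell equations and the Arzel\`a--Ascoli theorem, we may assume that
$$
j^\nu\rightharpoonup j\ \mbox{ in }L^2_TL^2,\qquad(E^\nu,B^\nu)\to(E,B)\ \mbox{ in }C_w([0,T];L^2).
$$
The limit solves the Maxwell equations with the current $j$. We subtract the two versions of (\ref{Zeq}), and obtain the energy identity
$$
\frac12\|(Z^\nu-Z)(t)\|_2^2=\frac12\|(Z^\nu-Z)(0)\|_2^2-\int_0^t\!\!\int(j^\nu-j)\cdot(E^\nu_\perp-E_\perp)\,dxds,
$$
in which $\|Z^\nu-Z\|_2^2=\|B^\nu-B\|_2^2+\|E^\nu_\perp-E_\perp\|_2^2$. The initial term tends to zero. By dominated convergence, so does $\int_0^T|\langle j,E^\nu_\perp-E_\perp\rangle|dt$. It is therefore enough to prove that
$$
Y^\nu=\sup_{0\leq t\leq T}\Big|\int_0^t\!\!\int j^\nu\cdot(E^\nu_\perp-E_\perp)\,dxds\Big|\to0.
$$

In the rest of the proof, $\|\cdot\|$ is the norm of $L^2_TL^2$. Choose $n_\nu\geq\nu$ with $\|(1-S_{n_\nu})E_\perp^\nu\|\leq1/\nu$. Fix $M\geq M_0$, and let $\chi^\nu$ be given by Proposition \ref{propbad} for the $\nu$-th solution, with $n=n_\nu$. From the decomposition
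$$
E_\perp^\nu-E_\perp=(1-\chi^\nu)(E_\perp^\nu-E_\perp)+\chi^\nu E_\perp^\nu-\chi^\nu E_\perp
$$
and (\ref{work}), we get
\begin{equation}\label{Ynu}
Y^\nu\leq C\|(1-\chi^\nu)(E^\nu_\perp-E_\perp)\|+\frac CM+C\|\chi^\nu E_\perp\|.
\end{equation}
The function $1-\chi^\nu$ vanishes outside the good set. For $k_0<n_\nu$, Proposition \ref{propgood} therefore gives
\begin{align*}
\|(1-\chi^\nu)(E^\nu_\perp-E_\perp)\|\leq{}&\|S_{k_0}(E^\nu_\perp-E_\perp)\|+\|(1-S_{k_0})E_\perp\|+\frac1\nu\\
&+Ce^{CM}\Big(\sum_{k>k_0}\|\Delta_kZ^\nu(0)\|_2^2+2^{-k_0/32}\Big)^{1/2}.
\end{align*}
We let first $\nu\to\infty$ and then $k_0\to\infty$. Since $S_{k_0}$ has finite rank and $Z^\nu(0)$ converges in $L^2$, it follows that the first term in (\ref{Ynu}) tends to zero for each fixed $M$.

For the last term in (\ref{Ynu}), the first bound in (\ref{work}) gives
$$
\|\chi^\nu E_\perp\|^2\leq\frac CM+\iint_{\{|E_\perp|^2>M\}}|E_\perp|^2\,dxdt.
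$$
The right-hand side does not depend on $\nu$, and it tends to zero as $M\to\infty$. Hence $Y^\nu\to0$.
\end{proof}

\section{Global existence: finite energy initial data}\label{sec5}

We now apply the Lions--Feireisl theory, as developed in \cite{FNP}, \cite[Chapters 6 and 7]{FEI} and \cite[Chapter 7]{NS}. In two dimensions it holds for all $\gamma>1$. On the torus, the operator $\nabla\Delta^{-1}$, acting on functions minus their means, replaces the Bogovskii operator. The third component of the velocity plays no role in the estimates of the density. We do not repeat the parts of this theory in which the force does not appear, and we check each step in which it does.

Fix a large exponent $\Gamma>\max\{4,\gamma\}$ for the artificial pressure. We shall use the Poincar\'e inequality \cite[Lemma 3.2]{FEI}
\begin{equation}\label{poin}
\|u\|_{H^1}\leq C\big(\|\nabla u\|_2+\|\sqrt\rho u\|_2\big),
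\end{equation}
where $C$ depends only on $\gamma$, a positive lower bound for $\|\rho\|_1$, and an upper bound for $\|\rho\|_\gamma$.

\begin{proposition}[Lions--Feireisl compactness]\label{proplf}
Let $0\leq\delta_\nu\to0$ and $P^\nu=(\rho^\nu)^\gamma+\delta_\nu(\rho^\nu)^\Gamma$. Let $(\rho^\nu,u^\nu)$ be renormalized solutions of the continuity equation on $[0,T]$, with the regularity (\ref{class}), such that
$$
\partial_t(\rho^\nu u^\nu)+\dv(\rho^\nu u^\nu\otimes u^\nu)+\nabla P^\nu-\dv\Sigma^\nu=F^\nu.
$$
Assume that $\rho^\nu|u^\nu|^2+P^\nu$ is bounded in $L^\infty_TL^1$, that $u^\nu$ is bounded in $L^2_TH^1$, and that $\rho^\nu(0)$ converges in $L^\gamma$. Assume also that $F^\nu$ is bounded in $L^2_TL^1$ and converges in distributions to $F\in L^2_TL^1$. Then, along a subsequence,
\begin{gather*}
\rho^\nu\to\rho\ \mbox{ in }C_w([0,T];L^\gamma)\mbox{ and in }L^1_TL^1,\qquad u^\nu\rightharpoonup u\ \mbox{ in }L^2_TH^1,\\
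\rho^\nu u^\nu\to\rho u\ \mbox{ in }C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}).
\end{gather*}
The limit is a renormalized solution of the continuity equation, and it solves the momentum equation with the pressure $\rho^\gamma$ and the force $F$.
\end{proposition}

\begin{proof}
Without the force, this is the vanishing artificial pressure limit of \cite[Section 4]{FNP}; see \cite{FEI} for general dimensions. That argument uses the momentum equation in three places.

(a) \emph{Compactness in time.} Since $L^1\subset H^{-2}$, the derivative $\partial_t(\rho^\nu u^\nu)$ is bounded in $L^2_TH^{-3}$. Thus $\rho^\nu u^\nu$ converges in $C_w([0,T];L^{2\gamma/(\gamma+1)})$, and hence in $C([0,T];H^{-1})$. It follows that $\rho^\nu u^\nu\otimes u^\nu\to\rho u\otimes u$ in distributions.

(b) \emph{Integrability of the pressure.} One tests against $\nabla\Delta^{-1}(\rho^\nu)^\vartheta$, suitably regularized, with $0<\vartheta<\min\{\gamma-1,\gamma/2\}$. Since $\gamma/\vartheta>2$, these functions are bounded in $L^\infty_TL^\infty$. The force thus contributes at most $C\|F^\nu\|_{L^1_TL^1}$, and the usual bound $\int_0^T\int P^\nu(\rho^\nu)^\vartheta dxdt\leq C$ is unchanged.

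(c) \emph{The effective viscous flux.} Let $T_l$ be the standard bounded truncations of the density, and denote weak limits by a bar. For $\varphi\in C_c^\infty((0,T)\times\T)$, one tests the $\nu$-th equation against $\varphi\nabla\Delta^{-1}T_l(\rho^\nu)$ and the limit equation against $\varphi\nabla\Delta^{-1}\overline{T_l(\rho)}$. By the renormalized continuity equation, $T_l(\rho^\nu)\to\overline{T_l(\rho)}$ in $C_w([0,T];L^4)$. The operator $\nabla\Delta^{-1}$ is compact from $L^4$ to $C(\T)$, so the test functions converge uniformly. On the other hand, $F^\nu\to F$ weakly as measures. The force terms therefore cancel in the limit, and one obtains the usual identity
$$
\overline{\rho^\gamma T_l(\rho)}-\overline{\rho^\gamma}\;\overline{T_l(\rho)}=(2\mu+\lambda)\Big(\overline{T_l(\rho)\dv u}-\overline{T_l(\rho)}\dv u\Big).
$$

The remaining steps are the bound for the oscillation defect measure, the renormalization of the limit, and the strong convergence of the densities. They use only this identity, the continuity equation, the uniform bounds and the convergence of the initial densities. They apply without change.
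\end{proof}

For finite $h$, the force in (\ref{app}) is smooth in space, and approximate solutions are obtained by the standard scheme.

\begin{proposition}\label{propapp}
Let $h\in\mathbb N$ and $\delta>0$, and take smooth initial data with positive density and divergence free magnetic field. Then system (\ref{app}), with $P=\rho^\gamma+\delta\rho^\Gamma$, has a global solution with these data. It has the regularity (\ref{class}), its density is renormalized, and it satisfies (\ref{energy}) with $\frac{\delta}{\Gamma-1}\int\rho^\Gamma dx$ added to the energy.
\end{proposition}

\begin{proof}
We use the scheme of \cite[Sections 2 and 3]{FNP}. For $\tau>0$, add $\tau\Delta\rho$ to the right-hand side of the continuity equation, and $-\tau(\nabla\rho\cdot\nabla)u$ to that of the momentum equation. Project the latter onto a finite dimensional space $X$ of trigonometric polynomials.

Given $u\in C([0,T];X)$, the last two lines of (\ref{app}) form a linear symmetric hyperbolic system with a smooth coefficient of order zero. It has a unique solution, and Bernstein's inequality gives
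\begin{equation}\label{H1field}
\frac d{dt}\|(E,B)\|_{H^1}^2\leq C\|S_hu\|_{W^{1,\infty}}\|(E,B)\|_{H^1}^2\leq C_h\|u\|_2\|(E,B)\|_{H^1}^2.
\end{equation}
By the $L^2$ estimate for differences, the map $u\mapsto S_h(j\times B)$ is Lipschitz from bounded subsets of $C([0,T];X)$ to $C([0,T];L^2)$. Its value at time $t$ depends only on $u$ up to time $t$. The usual contraction argument therefore gives a local Galerkin solution.

Since $S_h$ is self-adjoint,
$$
\int S_h(j\times B)\cdot u\,dx=-\int j\cdot(v\times B)\,dx=-\frac1\sigma\|j\|_2^2-\frac12\frac d{dt}\|(E,B)\|_2^2.
$$
Adding this identity to the energy identity of the fluid gives the stated energy inequality, so the Galerkin solution is global. Mass is conserved, and (\ref{poin}) bounds $u$ in $L^2_TH^1$, uniformly in $X$ and $\tau$.

By (\ref{H1field}), the field $(E,B)$ is bounded in $L^\infty_TH^1$, and its time derivative is bounded in $L^2_TL^2$, again uniformly in $X$ and $\tau$. Hence it is compact in $C([0,T];L^2)$. We now let $X$ increase to $L^2$, and then $\tau\to0$. In both limits, $u$ and $j$ converge weakly and $B$ converges strongly. Thus Ohm's law passes to the limit, and the force, which is bounded in $L^2_TL^\infty$, converges weakly to $S_h(j\times B)$.

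In these two limits the force enters the fluid estimates as in (a)--(c) above, the test functions being now built from $\nabla\Delta^{-1}\rho$. They are bounded and converge uniformly, because the densities converge in $C_w([0,T];L^\Gamma)$ and $\Gamma>2$. The rest of the argument is that of \cite{FNP}. The energy inequality is preserved by weak lower semicontinuity, and a diagonal argument in $T$ gives a global solution.
\end{proof}

It remains to put the pieces together.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
For part (i), choose smooth positive densities $\rho_0^\nu\to\rho_0$ in $L^\gamma$, and smooth velocities $u_0^\nu$ such that $\sqrt{\rho_0^\nu}u_0^\nu\to m_0/\sqrt{\rho_0}$ in $L^2$. Then choose $0<\delta_\nu\to0$ with $\delta_\nu\int(\rho_0^\nu)^\Gamma dx\to0$. Let $(\rho^\nu,u^\nu,E^\nu,B^\nu)$ be given by Proposition \ref{propapp}, with $h=h_\nu=\nu$, $\delta=\delta_\nu$, and the data $(\rho_0^\nu,\rho_0^\nu u_0^\nu,S_\nu E_0,S_\nu B_0)$. For part (ii), take the given sequence, and put $h_\nu=\infty$ and $\delta_\nu=0$.

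In both cases the initial energies converge to $\mathcal E_0$, and the masses converge to $\int\rho_0\,dx>0$. Fix $T>0$. By the energy inequality and (\ref{poin}), the solutions are admissible on $[0,T]$, with a constant $K$ independent of $\nu$. By Theorem \ref{thmcomp}, along a subsequence,
\begin{gather*}
B^\nu\to B\ \mbox{ in }C([0,T];L^2),\qquad E^\nu\to E\ \mbox{ in }C_w([0,T];L^2),\\
j^\nu\rightharpoonup j\ \mbox{ in }L^2_TL^2,\qquad u^\nu\rightharpoonup u\ \mbox{ and }\ S_{h_\nu}u^\nu\rightharpoonup u\ \mbox{ in }L^2_TH^1.
\end{gather*}
Consequently, in the sense of distributions,
$$
S_{h_\nu}u^\nu\times B^\nu\to u\times B,\qquad S_{h_\nu}(j^\nu\times B^\nu)\to j\times B.
$$
The limit thus satisfies the Maxwell equations and Ohm's law. Since $j\in L^2_TL^2$, Duhamel's formula shows that $(E,B)\in C([0,T];L^2)$.

The forces $F^\nu=S_{h_\nu}(j^\nu\times B^\nu)$ are bounded in $L^2_TL^1$, so Proposition \ref{proplf} applies. After a further extraction, it shows that the limit $(\rho,u)$ solves the first two equations of (\ref{nsm}), with a renormalized density. The initial condition follows from the convergence of $\rho^\nu$, $\rho^\nu u^\nu$, $E^\nu$ and $B^\nu$ in spaces of weakly continuous functions. Inequality (\ref{energy}) follows from the convergence of the initial energies and weak lower semicontinuity. Finally, a diagonal argument over $T\in\mathbb N$ gives a global solution and completes the proof of both parts.
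\end{proof}

\begin{thebibliography}{99}

\bibitem{ALI} S.~Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math., \textbf{145} (2001), 597--618.

\bibitem{AG} D.~Ars\'enio, I.~Gallagher, \emph{Solutions of Navier--Stokes--Maxwell systems in large energy spaces}, Trans. Amer. Math. Soc., \textbf{373} (2020), 3853--3884.

\bibitem{AHS} D.~Ars\'enio, H.~Houamed, B.~Said-Houari, \emph{Global unique solutions to the planar inhomogeneous Navier--Stokes--Maxwell equations}, arXiv:2403.18500.

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, Heidelberg, 2011.

\bibitem{BG} H.~Brezis, T.~Gallou\"et, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal., \textbf{4} (1980), 677--681.

\bibitem{BW} H.~Brezis, S.~Wainger, \emph{A note on limiting cases of Sobolev embeddings and convolution inequalities}, Comm. Partial Differential Equations, \textbf{5} (1980), 773--789.

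\bibitem{CM} D.~Cioranescu, F.~Murat, \emph{A strange term coming from nowhere}, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, Boston, 1997, 45--93.

\bibitem{DF} B.~Ducomet, E.~Feireisl, \emph{The equations of magnetohydrodynamics: on the interaction between matter and radiation in the evolution of gaseous stars}, Comm. Math. Phys., \textbf{266} (2006), 595--629.

\bibitem{FEI} E.~Feireisl, \emph{Dynamics of Viscous Compressible Fluids}, Oxford University Press, Oxford, 2004.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, H.~Petzeltov\'a, \emph{On the existence of globally defined weak solutions to the Navier--Stokes equations}, J. Math. Fluid Mech., \textbf{3} (2001), 358--392.

\bibitem{GIM} P.~Germain, S.~Ibrahim, N.~Masmoudi, \emph{Well-posedness of the Navier--Stokes--Maxwell equations}, Proc. Roy. Soc. Edinburgh Sect. A, \textbf{144} (2014), 71--86.

\bibitem{HW} X.~Hu, D.~Wang, \emph{Global existence and large-time behavior of solutions to the three-dimensional equations of compressible magnetohydrodynamic flows}, Arch. Ration. Mech. Anal., \textbf{197} (2010), 203--238.

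\bibitem{IMAI} I.~Imai, \emph{General principles of magneto-fluid dynamics}, Progr. Theoret. Phys. Suppl., \textbf{24} (1962), 1--34.

\bibitem{JL} S.~Jiang, F.~Li, \emph{Rigorous derivation of the compressible magnetohydrodynamic equations from the electromagnetic fluid system}, Nonlinearity, \textbf{25} (2012), 1735--1752.

\bibitem{KAW} S.~Kawashima, \emph{Smooth global solutions for two-dimensional equations of electro-magneto-fluid dynamics}, Japan J. Appl. Math., \textbf{1} (1984), 207--222.

\bibitem{KS} S.~Kawashima, Y.~Shizuta, \emph{Magnetohydrodynamic approximation of the complete equations for an electromagnetic fluid}, Tsukuba J. Math., \textbf{10} (1986), 131--149.

\bibitem{LAN} N.~S.~Landkof, \emph{Foundations of Modern Potential Theory}, Springer, New York, 1972.

\bibitem{LT} J.~Li, E.~S.~Titi, \emph{Global well-posedness of the 2D Boussinesq equations with vertical dissipation}, Arch. Ration. Mech. Anal., \textbf{220} (2016), 983--1001.

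\bibitem{LIONS} P.-L.~Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, New York, 1998.

\bibitem{MAS} N.~Masmoudi, \emph{Global well posedness for the Maxwell--Navier--Stokes system in 2D}, J. Math. Pures Appl., \textbf{93} (2010), 559--571.

\bibitem{MZ} C.~Miao, X.~Zheng, \emph{Global well-posedness for the two-dimensional Maxwell--Navier--Stokes equations}, arXiv:1607.07643.

\bibitem{MOR} C.~S.~Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A, \textbf{306} (1968), 291--296.

\bibitem{NRS} A.~Nagel, W.~Rudin, J.~H.~Shapiro, \emph{Tangential boundary behavior of functions in Dirichlet-type spaces}, Ann. of Math., \textbf{116} (1982), 331--360.

\bibitem{NS} A.~Novotn\'y, I.~Stra\v{s}kraba, \emph{Introduction to the Mathematical Theory of Compressible Flow}, Oxford University Press, Oxford, 2004.

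\bibitem{PW} P.~I.~Plotnikov, W.~Weigant, \emph{Isothermal Navier--Stokes equations and Radon transform}, SIAM J. Math. Anal., \textbf{47} (2015), 626--653.

\bibitem{TAR} L.~Tartar, \emph{Some existence theorems for semilinear hyperbolic systems in one space variable}, MRC Technical Summary Report 2164, University of Wisconsin, Madison, 1980.

\bibitem{TRU} N.~S.~Trudinger, \emph{On imbeddings into Orlicz spaces and some applications}, J. Math. Mech., \textbf{17} (1967), 473--483.

\bibitem{YU1} C.~Yu, \emph{Global finite-energy weak solutions to the Navier--Stokes--Maxwell in 1D}, arXiv:2609.24960.

\bibitem{YU2} C.~Yu, \emph{Spectral compactness and critical Lorentz defects for Maxwell--Ohm evolution with prescribed velocity}, arXiv:2609.24962.

\end{thebibliography}

\end{document}
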